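\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sym}{\mathbb{S}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\divv}{\operatorname{div}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}

\title[Quadratic reaction-anisotropic-diffusion systems]{Global Wellposedness and Blow-up for\\ Quadratic Reaction-Anisotropic-Diffusion Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

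\begin{abstract}
Reaction-diffusion systems with quadratic nonlinearities and control of mass have global regular solutions in every dimension if the diffusions are scalar constants. We determine exactly when this remains true for diffusion tensors. For a finite set $\DD$ of constant tensors on the torus of dimension $N\geq3$, it holds if and only if $\alpha(\DD)\geq N-2$, where $\alpha(\DD)$ is the self-similar exponent of an associated Bellman equation. Otherwise, in every domain, finite time blow-up occurs for a network of reversible reactions $C_a+C_b\rightleftharpoons C_{a'}+C_{b'}$ with mass-action kinetics and detailed balance. This already happens in dimension three, with two scalar diffusions and a third one whose anisotropy is arbitrarily weak. We also prove global existence for time-space dependent tensors and advection fields, under a compatibility condition at the boundary. In all dimensions, this covers the dispersion tensors $D_0+d_iI$ of porous media, and the reaction $C_1+C_2\rightleftharpoons C_3+C_4$ with four different tensors.
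\end{abstract}
\maketitle

\section{Introduction}

The molar concentrations $c_1,\ldots,c_P$ in a reacting mixture obey balance laws
\begin{equation}\label{balance}
\partial_tc_i+\divv(-D_i\nabla c_i+c_iu_i)=f_i(c),
\end{equation}
in which $u_i$ is an advection field and $D_i$ is a symmetric positive definite matrix. Elementary reactions rarely involve more than two molecules, so that mass-action kinetics typically leads to \emph{quadratic} production rates $f_i$. The form of the $D_i$ is dictated by the medium, and three situations should be distinguished.
\begin{enumerate}
\item[(i)] \emph{Isotropic media.} In a dilute solution one has $D_i=d_iI$, with diffusivities $d_i$ that may differ by orders of magnitude.
\item[(ii)] \emph{Dispersion.} A flow through a porous medium adds a tensor $D_0$ which is common to all species, so that $D_i=D_0+d_iI$.
\item[(iii)] \emph{Structured media.} In crystals, fibrous tissues or layered materials, molecules of different size feel the microstructure differently. The anisotropy itself then depends on the species.
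\end{enumerate}
The model example is the reaction $C_1+C_2\rightleftharpoons C_3+C_4$, for which
\begin{equation}\label{four}
f_1=f_2=-f_3=-f_4=-k(c_1c_2-\kappa c_3c_4),\qquad k,\kappa>0.
\end{equation}
Here solutions stay nonnegative, the total mass is conserved and an entropy decreases. The basic question is whether such solutions remain bounded on bounded time intervals; see the survey \cite{Pierre}.

In case (i), with constant $d_i$ and no advection, the answer is affirmative in every dimension. After the pioneering work of Kanel \cite{Kanel}, this was proved by Caputo, Goudon and Vasseur \cite{CGV} and by Souplet \cite{Souplet} for quadratic systems with an entropy inequality, and by Fellner, Morgan and Tang \cite{FMT} under control of mass alone. A short proof for \eqref{four} in dimensions $N\le3$ was recently given in \cite{BDD}. The blow-up examples of Pierre and Schmitt \cite{PS1,PS2} have superquadratic growth and do not come from reversible chemistry.

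Much less is known for tensors. Bothe, Fischer, Pierre and Rolland \cite{BFPR} pointed out the lack of a global theory for \eqref{balance} and proved global wellposedness when $f$ has a triangular structure. Their result covers $C_1+C_2\rightleftharpoons C_3$, but not \eqref{four}. Goudon and Vasseur \cite{GV} treat quadratic systems with entropy for $N\leq2$. Fitzgibbon, Morgan, Tang and Yin \cite{FMTY} allow measurable tensors, with intermediate sums of the $f_i$ of order less than $1+2/N$. Fischer \cite{Fischer} constructs global renormalized solutions, which need not be bounded. To our knowledge, the quadratic problem has remained open in cases (ii) and (iii) for every $N\geq3$, even for \eqref{four}. The known proofs for case (i) rest on the fact that the total mass $w$ solves an equation $\partial_tw=\Delta(aw)$ with a bounded \emph{scalar} function $a$, and this structure is lost for tensors.

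In the present paper we show that the quadratic theorem is in general \emph{false} for tensors, and we find its exact range of validity. To a finite set $\DD$ of tensors we attach one number $\alpha(\DD)$. It measures how strongly mass can be focused by switching between the diffusions in $\DD$. If $\alpha(\DD)\geq N-2$, all quadratic systems with control of mass on the torus are globally wellposed. If $\alpha(\DD)<N-2$, blow-up occurs for a closed network of reversible bimolecular reactions with constant rate coefficients and detailed balance. Thus the entropy does not move the threshold.

The criterion separates the three situations above. Tensors lying on one affine line always satisfy $\alpha>N-2$. This gives global existence in cases (i) and (ii), also with variable coefficients and advection. It gives the same for \eqref{four} in case (iii), because there each species belongs to a conservation law involving only two tensors. On the other hand, any two non-proportional tensors, together with a sufficiently slow third one, satisfy $\alpha<N-2$.

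Several earlier ideas enter the proofs. Decay of the mass in small balls is also the key estimate in \cite{CGV}; we obtain it from a test function which is a supersolution for all the diffusions at once. The use of duality and of rational self-similar functions to produce blow-up goes back to \cite{PS1}. The main new step is algebraic: with the help of P\'olya's theorem on positive polynomials, we turn a mass-conserving self-similar profile into an \emph{exact} solution of a reversible bimolecular network. This solution is then localized by adjusting finitely many unstable modes and by an inner-outer decomposition, two techniques familiar from scalar blow-up problems (see, e.g., \cite{CRS,CDM}).

\section{Main Results}

We always assume $N\geq3$. The set $\Omega$ is either a bounded domain of $\R^N$ with $C^2$ boundary and outer unit normal $\nu$, or the torus $\T^N=\R^N/\mathbb{Z}^N$, for which all conditions on $\partial\Omega$ are void. We put $Q_T=(0,T)\times\Omega$ and denote by $\Sym$ the set of symmetric positive definite $N\times N$ matrices. The system under study is
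\begin{equation}\label{sys}
\left.
\begin{array}{rcll}
\partial_tc_i+\divv(-D_i\nabla c_i+c_iu_i)&=&f_i(t,x,c)&\mbox{ on }(0,\infty)\times\Omega,\\[1mm]
(-D_i\nabla c_i+c_iu_i)\cdot\nu&=&0&\mbox{ on }(0,\infty)\times\partial\Omega,\\[1mm]
c_i(0,\cdot)&=&c_i^0&\mbox{ on }\Omega,
\end{array}
\right\}
\end{equation}
for $i=1,\ldots,P$. We use the following hypotheses.
\begin{enumerate}
\item[\bf(H1)] $c^0\in L^\infty(\Omega;\R_+^P)$.
\item[\bf(H2)] $D_i\in C(\R_+\times\overline\Omega;\Sym)$, and $\nabla D_i$, $u_i$ belong to $L^\infty(Q_T)$ for all $T>0$.
\item[\bf(H3)] $f\in C^1(\R_+\times\overline\Omega\times\R^P;\R^P)$ is quasi-positive and quadratic: for $y\in\R^P_+$ and $t\le T$,
$$f_i(t,x,y)\geq0\ \mbox{ if }y_i=0,\qquad |\nabla_yf(t,x,y)|\leq C_T(1+|y|).$$
\item[\bf(H4)] $\{1,\ldots,P\}$ is covered by subsets $J$, called \emph{blocks}, for each of which there are $q_i>0$ and $b\geq0$ with
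$$\sum_{i\in J}q_if_i(t,x,y)\leq b\Big(1+\sum_{i\in J}q_iy_i\Big)\quad\mbox{ on }\R_+\times\overline\Omega\times\R_+^P.$$
\end{enumerate}
The usual control of mass is {\bf(H4)} with a single block. As in \cite{BFPR}, a \emph{solution on $[0,T]$} is a nonnegative weak solution with
$$c_i\in C([0,T];L^2(\Omega))\cap L^2(0,T;W^{1,2}(\Omega))\cap L^\infty(Q_T).$$
It is \emph{global} if it is a solution on every $[0,T]$. Bounded weak solutions are unique, by the energy estimate and Gronwall's lemma.

Let $\DD\subset\Sym$ be finite and nonempty. By a theorem of Armstrong and Trokhimtchouk \cite[Theorem 1.1]{AT}, there is a unique number $\alpha=\alpha(\DD)>0$ for which the Bellman equation
\begin{equation}\label{bellman}
\partial_t\Phi=\max_{D\in\DD}D:\nabla^2\Phi\quad\mbox{ on }(0,\infty)\times\R^N
\end{equation}
has a solution satisfying, for some $a,C>0$,
\begin{equation}\label{Phi}
\Phi(\lambda^2t,\lambda x)=\lambda^{-\alpha}\Phi(t,x)\quad(\lambda>0),\qquad 0<\Phi(1,x)\leq Ce^{-a|x|^2}.
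\end{equation}
(In the notation of \cite{AT}, $\alpha=2\alpha^+$.) For a single tensor, $\Phi$ is the heat kernel and $\alpha=N$. Our first result concerns global existence.

\begin{theorem}\label{th:global}
Assume {\bf(H1)--(H4)} and suppose that, for every block $J$,
\begin{enumerate}[\rm(a)]
\item $\alpha(\{D_i(t,x):i\in J\})>N-2$ at each point of $\R_+\times\overline\Omega$;
\item the vectors $D_i(t,x)\nu(x)$, $i\in J$, are parallel at each point of $\R_+\times\partial\Omega$.
\end{enumerate}
Then System \eqref{sys} has a unique global solution.
\end{theorem}

By a \emph{binary network} we mean a finite family of reactions $C_{a_r}+C_{b_r}\rightleftharpoons C_{a'_r}+C_{b'_r}$, in which indices may be repeated, with mass-action kinetics:
\begin{equation}\label{network}
f(c)=\sum_rk_r\big(c_{a_r}c_{b_r}-\kappa_rc_{a'_r}c_{b'_r}\big)\,\omega_r,\qquad
\omega_r=\mathbf{e}_{a_r'}+\mathbf{e}_{b_r'}-\mathbf{e}_{a_r}-\mathbf{e}_{b_r}.
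\end{equation}
Here $k_r,\kappa_r>0$ are constants and $(\mathbf{e}_i)$ is the standard basis of $\R^P$. The network satisfies \emph{detailed balance} if all brackets in \eqref{network} vanish at some $c^*\in(0,\infty)^P$. In this case {\bf(H3)} and {\bf(H4)} hold, and
$$\sum_if_i(c)=0,\qquad\sum_if_i(c)\log(c_i/c_i^*)\leq0\quad\mbox{ on }(0,\infty)^P.$$

\begin{theorem}\label{th:blow}
Let $\DD\subset\Sym$ be finite with $\alpha(\DD)<N-2$. There exist a binary network with detailed balance and constant tensors $D_i\in\DD$ with the following property. For every $\Omega$ and every $x_0\in\Omega$, there are $T>0$ and positive data $c^0\in C^\infty(\overline\Omega)^P$, constant near $\partial\Omega$, such that the solution of \eqref{sys} with $u_i=0$ exists on $[0,T')$ exactly for $T'\le T$, and
$$\lim_{t\nearrow T}\,(T-t)\,c_i(t,x_0)\in(0,\infty)\quad\mbox{ for all }i.$$
\end{theorem}

For constant coefficients on the torus we can also decide the case of equality, which gives a complete characterization.

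\begin{theorem}\label{th:iff}
Let $\DD\subset\Sym$ be finite, $\Omega=\T^N$ and $u_i=0$. The following are equivalent.
\begin{enumerate}[\rm(i)]
\item $\alpha(\DD)\geq N-2$.
\item Every system \eqref{sys} with constant tensors $D_i\in\DD$ which satisfies {\bf(H1)}, {\bf(H3)} and {\bf(H4)} has a global solution.
\item Every binary network with detailed balance, constant tensors $D_i\in\DD$ and smooth positive data has a global solution.
\end{enumerate}
\end{theorem}

The next statement locates $\alpha(\DD)$ in the cases of interest.

\begin{proposition}\label{prop:alpha}
{\rm(i)} If $\DD$ is contained in an affine line of matrices, in particular if $\DD$ has at most two elements, then $\alpha(\DD)>N-2$.

{\rm(ii)} If $A,B,E\in\Sym$ and $A,B$ are not proportional, then $\alpha(\{A,B,\delta E\})<N-2$ for all sufficiently small $\delta>0$.
\end{proposition}

Theorem \ref{th:global} and Proposition \ref{prop:alpha}(i) immediately give the following; in part (ii) the blocks are $\{1,3\}$ and $\{2,4\}$.

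\begin{corollary}\label{cor:global}
Under {\bf(H1)} and {\bf(H2)}, System \eqref{sys} has a unique global solution in each of the following cases.
\begin{enumerate}[\rm(i)]
\item $f$ satisfies {\bf(H3)} and {\bf(H4)}, $D_i=D_0(t,x)+d_i(t,x)I$, and $\nu$ is an eigenvector of $D_0$ on $\partial\Omega$.
\item $f$ is given by \eqref{four}, and $D_1\nu\parallel D_3\nu$, $D_2\nu\parallel D_4\nu$ on $\partial\Omega$. On the torus, the four tensors are arbitrary.
\end{enumerate}
\end{corollary}

Part (i) applies to the classical dispersion tensor $D_0=a_T|v|I+(a_L-a_T)\,v\otimes v/|v|$ (see \cite{Bear}) whenever the flow $v$ is Lipschitz continuous and tangent to the wall. In the opposite direction, Theorem \ref{th:blow} and Proposition \ref{prop:alpha}(ii) yield

\begin{corollary}\label{cor:blow}
Let $N=3$ and $\eps>0$. For all sufficiently small $\delta>0$ there is a binary network with detailed balance, each of whose species has one of the diffusion tensors
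$$I,\qquad\delta I,\qquad\operatorname{diag}(1,1,1+\eps),$$
which in every $\Omega$ has a solution with smooth positive data that blows up in finite time.
\end{corollary}

\begin{remark}
Three different tensors are needed for blow-up on the torus, by Proposition \ref{prop:alpha}(i), and in dimensions $N\le2$ regularity is known from \cite{GV}. The network in Theorem \ref{th:blow} is finite, but the proof gives no useful bound for its size. We do not know whether condition (b) can be dropped from Theorem \ref{th:global}. Note also that {\bf(H2)} is stronger than the $L^r$-hypotheses under which triangular systems are treated in \cite{BFPR}.
\end{remark}

\section{Homogeneous supersolutions}\label{S3}

For $D\in\Sym$ let $L_D=\partial_t-D:\nabla^2$, and let $K_D$ be its fundamental solution, equal to zero for $t\leq0$. For $z=(t,x)$ and $\lambda>0$ we write
$$\lambda\circ z=(\lambda^2t,\lambda x),\qquad\varrho(z)=(t^2+|x|^4)^{1/4},\qquad Z=\R^{1+N}\setminus\{0\},\qquad X=\{\varrho=1\}.$$
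A function $h$ has \emph{degree} $k$ if $h(\lambda\circ z)=\lambda^kh(z)$. Accordingly, a Radon measure $V$ has degree $k$ if $V(\lambda\circ E)=\lambda^{N+2+k}V(E)$. The nonnegative measures of degree $2-N$ on $Z$ correspond to the finite nonnegative measures $\sigma$ on the compact set $X$ through
\begin{equation}\label{polar}
\int\psi\,dV=\int_X\int_0^\infty\psi(\lambda\circ\xi)\,\lambda^3\,d\lambda\,d\sigma(\xi).
\end{equation}
If $V$ has degree $k>-N$, then $|V|(\{\varrho\le r\})=o(r^2)$. By a cut-off argument, an inequality $(a\partial_t-D:\nabla^2)V\geq0$ with constant coefficients then extends from $Z$ to $\R^{1+N}$. We refer to this as \emph{removability of the origin}.

The right-hand side of \eqref{bellman} is convex in $\nabla^2\Phi$. By the interior Evans--Krylov estimates (see \cite{Wang}), $\Phi$ is therefore of class $C^{1,2}$, and $\partial_t\Phi,\nabla\Phi,\nabla^2\Phi$ also have Gaussian decay at $t=1$. In particular, for any $k\in\R$, the function $t^k\Phi$ extended by zero to $t\le 0$ is of class $C^{1,2}$ on $Z$.

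\begin{lemma}\label{lem:comp}
Let $V\neq0$ be a nonnegative Radon measure of degree $-\beta$ on $(0,\infty)\times\R^N$ with $L_DV\geq0$ for all $D\in\DD$. Then $\beta\leq\alpha(\DD)$.
\end{lemma}

\begin{proof}
Take $0\leq\eta\in C_c^\infty((0,\infty)\times\R^N)$ with $\int\eta\,dV>0$, and put $\widetilde V(z)=\int\eta(z'-z)\,dV(z')$. This function is smooth and nonnegative on $\{t\geq0\}$, positive at the origin, and $L_D\widetilde V\geq0$ for all $D\in\DD$. By the maximum principle, $\widetilde V(t)\geq K_D(t)*g$ for some nonzero $0\le g\in C_c(\R^N)$. Hence $\widetilde V(t_0,\cdot)\geq\eps\Phi(1,\cdot)$ for $t_0$ large and $\eps>0$ small.

At each point, the difference $\widetilde V(t_0+t,x)-\eps\Phi(1+t,x)$ is a supersolution for a tensor $D$ which realizes the maximum in \eqref{bellman}. Its negative part tends to zero as $|x|\to\infty$, locally uniformly in $t$. So the difference is nonnegative for all $t\geq0$. Integration over $(R^2,2R^2)\times B_R$ gives, for large $R$,
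$$R^{N+2-\alpha}\leq C\,V\big((R^2,3R^2)\times B_{2R}\big)=C'R^{N+2-\beta},$$
and the claim follows.
\end{proof}

Let $Z_+=Z\cap\{t\geq0\}$. A \emph{barrier of order $\beta$} for $\DD$ is a positive function $V\in C^{1,2}(Z_+)$ of degree $-\beta$ with $L_DV>0$ on $Z_+$ for all $D\in\DD$. As $X\cap Z_+$ is compact, these inequalities survive small perturbations of the tensors.

\begin{lemma}\label{lem:barrier}
For $\beta>0$, the following are equivalent.
\begin{enumerate}[\rm(a)]
\item $\beta<\alpha(\DD)$.
\item There is $0\le V_1\in C^{1,2}(Z_+)$ of degree $-\beta$ with $L_DV_1>0$ on $\{t>0\}$ for all $D\in\DD$.
\item There is a barrier of order $\beta$ for $\DD$.
\end{enumerate}
In particular, $\alpha$ is lower semicontinuous with respect to the tensors.
\end{lemma}

\begin{proof}
If (a) holds, then $V_1=t^{(\alpha-\beta)/2}\Phi$ satisfies (b), because $L_D\Phi\geq0$.

Assume (b), and let $s=t+|x|^2$ and $V_2=(1+Mt/s)s^{-\beta/2}$. At $t=0$ we have $L_DV_2\geq(M-C)|x|^{-\beta-2}$, with $C$ independent of $M$. Fix $M>C$. Then $L_DV_2>0$ on $X\cap\{0\leq t\leq\eps\}$ for some $\eps>0$, while $L_DV_1$ has a positive lower bound on $X\cap\{t\geq\eps\}$. Thus $V_1+\eta V_2$ is a barrier for small $\eta>0$.

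Finally, if $V$ is a barrier of order $\beta$, then $s^{-\eps}V$ is a barrier of order $\beta+2\eps$ for small $\eps>0$. Lemma \ref{lem:comp} gives (a).
\end{proof}

\section{Proof of Theorem \ref{th:global}}\label{S4}

Fix $T>0$ and a smooth function $\eta:\R_+\to[0,1]$ with compact support, equal to $1$ on $[0,1]$. For $n\geq T$, replace $f$ by the bounded function $f^n=\eta(t/n)\eta(|y|/n)f$. The resulting system has a global solution $c=c^n$, by standard theory or by \cite[Theorem 1]{BFPR}. Moreover, $f^n$ satisfies {\bf(H4)} and
\begin{equation}\label{growth}
|f^n_i|\leq C(1+|y|^2),\qquad f^n_i\geq-C(1+|y|)\,y_i\quad\mbox{ on }Q_T\times\R_+^P.
\end{equation}
Here and below, constants are independent of $n$. It suffices to bound $c$ in $L^\infty(Q_T)$ uniformly in $n$, because $c^n$ then solves \eqref{sys} on $[0,T]$ for large $n$.

\begin{lemma}\label{lem:small}
Such a bound holds if
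$$\kappa(\rho):=\sup_{n,i}\ \sup_{t\in[0,T],\,x_0\in\overline\Omega}\ \rho^{2-N}\int_{\Omega\cap B_\rho(x_0)}c^n_i(t,x)\,dx\longrightarrow0\quad\mbox{ as }\rho\to0.$$
\end{lemma}

\begin{proof}
The Green function of the linear part of the $i$-th equation, with the no-flux condition, satisfies
$$0\leq\Gamma_i(t,x;t',y)\leq C(t-t')^{-N/2}\exp\Big(-\frac{|x-y|^2}{C(t-t')}\Big),\qquad0\leq t'<t\leq T.$$
This holds for bounded measurable coefficients on bounded Lipschitz domains \cite{Daners}. For the torus, use \cite{Aronson} and periodic functions on $\R^N$. Let $M=1+\max_i\|c_i\|_{L^\infty(Q_T)}$ and $0<h\le1$. Apply Duhamel's formula on $[\max\{0,t-h\},t]$ and cover space by balls of radius $\sqrt h$. With \eqref{growth} we get
$$M\leq C_0\big(1+h^{-1}\kappa(\sqrt h)+hM^2\big),\qquad C_0\ge1.$$
Choose $h=(4C_0M)^{-1}$. If $\kappa(\sqrt h)\leq(4C_0)^{-2}$, then $M\leq2C_0$. Otherwise $h$ is bounded from below, and $M$ is again bounded.
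\end{proof}

Fix a block $J$, and put $w=\sum_{i\in J}q_ic_i$ and $\DD(t,x)=\{D_i(t,x):i\in J\}$. By (a) and lower semicontinuity, there is $\beta\in(N-2,N)$ with $\beta<\alpha(\DD(t,x))$ on $\overline{Q_T}$. In view of Lemma \ref{lem:small}, we only have to bound
$$m(x_0,\rho)=\rho^{-\beta}\sup_{t\in[0,T]}\int_{\Omega\cap B_\rho(x_0)}w(t,x)\,dx.$$

\emph{Choice of the barriers.} For $(t_*,x_*)\in\overline{Q_T}$, let $V$ be a barrier of order $\beta$ for $\DD(t_*,x_*)$. If $x_*\in\partial\Omega$, we modify it as follows. Let $\nu_*=\nu(x_*)$, and let $\gamma$ be the common direction of the vectors $D\nu_*$, $D\in\DD(t_*,x_*)$, normalized by $\gamma\cdot\nu_*=1$. The reflection $Sx=x-2(x\cdot\nu_*)\gamma$ satisfies $SDS^{\sf T}=D$ for all these $D$. Therefore
$$V(t,x)+V(t,Sx)+\eps\,(x\cdot\nu_*)(t+|x|^2)^{-(\beta+1)/2}$$
is a barrier for small $\eps>0$, and we call it $V$ again. Since $S$ fixes $\nu_*^\perp$ and $S\gamma=-\gamma$, we have $\gamma\cdot\nabla V>0$ where $x\cdot\nu_*=0$. By homogeneity and compactness, there is $\eps'>0$ such that $\gamma'\cdot\nabla V>0$ whenever $|\gamma'-\gamma|\leq\eps'$ and $|x\cdot\nu_*|\leq\eps'|x|$. The last condition holds for differences of boundary points close to $x_*$.

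We normalize all barriers by $V\leq\varrho^{-\beta}$. By compactness of $\overline{Q_T}$ and of $[0,T]\times\partial\Omega$, there are $R_0\in(0,1/2)$ and finitely many of them with the following property. Let $t_0\in[0,T]$ and $0<\rho\leq R\leq R_0$, and assume that
\begin{equation}\label{alt}
x_0\in\partial\Omega\quad\mbox{ or }\quad B_R(x_0)\subset\Omega.
\end{equation}
Evaluate $V$ and $\varrho$ at $(t_0+\rho^2-t,x-x_0)$. Then one of these barriers satisfies, for $0\le t\leq t_0$, $\varrho\leq R$ and $i\in J$,
\begin{equation}\label{super}
\LL_i^*V\leq0\ \mbox{ in }\Omega,\qquad D_i\nabla V\cdot\nu\geq0\ \mbox{ on }\partial\Omega,
\end{equation}
where $\LL_i^*=\partial_t+\divv(D_i\nabla\,\cdot\,)+u_i\cdot\nabla$. Indeed, the principal part with frozen coefficients contributes at most $-\varrho^{-\beta-2}/C$. The oscillation of $D_i$ contributes $o(1)\varrho^{-\beta-2}$, and the first order terms contribute $O(\varrho^{-\beta-1})$.

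\emph{Decay of the local mass.} Let $\Theta$ be smooth and nondecreasing, with $\Theta=0$ on $[0,1]$ and $\Theta(s)=s$ for $s\geq2$. Put $\psi=R^{-\beta}\Theta(R^\beta V)$. This function vanishes for $\varrho\geq R$, and $\varrho\geq R/C$ wherever $\Theta''(R^\beta V)\neq0$. Hence \eqref{super} gives
$$\LL_i^*\psi\leq CR^{-\beta-2}\mathbf 1_{B_R(x_0)},\qquad D_i\nabla\psi\cdot\nu\geq0\ \mbox{ on }\partial\Omega,\qquad\int_\Omega\psi\,dx\leq CR^{N-\beta}\le C.$$
We test the equations of the block with $q_i\psi$ and use {\bf(H4)}:
\begin{align*}
\frac d{dt}\int_\Omega w\psi&\leq\sum_{i\in J}q_i\Big(\int_\Omega c_i\,\LL_i^*\psi-\int_{\partial\Omega}c_i\,D_i\nabla\psi\cdot\nu\Big)+b\int_\Omega(1+w)\psi\\
&\leq CR^{-2}m(x_0,R)+C+b\int_\Omega w\psi.
\end{align*}
At time $\max\{0,t_0-R^2\}$ we have $\int_\Omega w\psi\leq C$, since either $\psi=0$ or $w$ is given by the initial data. At time $t_0$ we have $\psi\geq\rho^{-\beta}/C$ on $B_\rho(x_0)$, provided that $\rho/R$ is smaller than a fixed constant. Gronwall's lemma and the supremum over $t_0$ give
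\begin{equation}\label{decay}
m(x_0,\rho)\leq C\big(1+m(x_0,R)\big)\quad\mbox{ for }0<\rho\leq R\leq R_0\mbox{ under }\eqref{alt};
\end{equation}
for the remaining values of $\rho/R$ this inequality is trivial.

Testing with $\psi=1$ bounds the total mass, so that $m(x_0,R)\leq C$ for $R\geq R_0$. By \eqref{decay}, $m(x_0,\rho)\leq C$ for all $x_0\in\partial\Omega$ and $\rho>0$. Now let $x_0\in\Omega$ and $d=\min\{R_0,\operatorname{dist}(x_0,\partial\Omega)\}$. For $\rho\geq d$, either $\rho\geq R_0$ or $B_\rho(x_0)$ lies in a ball of radius $2\rho$ centered on $\partial\Omega$, so that $m(x_0,\rho)\leq C$. For $\rho<d$ we use \eqref{decay} with $R=d$. Thus $m$ is bounded for every block, and $\kappa(\rho)\leq C\rho^{\beta-N+2}\to0$. \qed

\section{Proof of Theorem \ref{th:blow}}\label{S5}

The core of the proof is the following statement.

\begin{proposition}\label{prop:entire}
If $\alpha(\DD)<N-2$, there are a binary network with detailed balance, tensors $D_i\in\DD$ and positive functions $U_i\in C^\infty(Z)$ of degree $-2$ such that $L_{D_i}U_i=f_i(U)$ on $Z$.
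\end{proposition}

Write $\DD=\{A_1,\ldots,A_M\}$ and $L^k=L_{A_k}$. Let $\PP_m$ be the space of restrictions to $X$ of polynomials of degree at most $m$ on $\R^{1+N}$, and let $\xi=(\xi_0,\xi')=(t/\varrho^2,x/\varrho)\in X$. Since $\partial_t\varrho=\xi_0/(2\varrho)$ and $\nabla\varrho=|\xi'|^2\xi'$, the formula
$$L^k\big(\varrho^{-2}p(\xi)\big)=\varrho^{-4}(\LL^kp)(\xi)$$
defines linear maps $\LL^k:\PP_m\to\PP_{m+6}$. Likewise, $L^k$ maps $\log\varrho$ and every polynomial in $\xi$ to $\varrho^{-2}$ times a polynomial in $\xi$. We first construct profiles which merely conserve mass.

\begin{lemma}\label{lem:profile}
If $\alpha(\DD)<N-2$, there are polynomials $W_1,\ldots,W_M$ and $h$ such that, on $X$,
$$W_k>0,\qquad\sum_k\LL^kW_k=0,\qquad\LL^1h>0.$$
\end{lemma}

\begin{proof}
\emph{Step 1.} We claim that there are positive $w_k\in C^\infty(Z)$ of degree $-2$ with $\sum_kL^kw_k<0$. Otherwise, the convex cone formed by the restrictions to $X$ of the functions $-\sum_kL^kw_k$ does not meet the open cone of positive functions in $C(X)$. By the Hahn--Banach theorem, there is then a nonzero measure $\sigma\geq0$ on $X$ such that $\int_XL^kw\,d\sigma\geq0$ for each $k$ and each smooth $w\geq0$ of degree $-2$.

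Given $0\leq\psi\in C_c^\infty(Z)$, we take $w(z)=\int_0^\infty\psi(\lambda\circ z)\lambda\,d\lambda$. We find that $L^k\psi$ has a nonnegative integral with respect to the measure \eqref{polar}. The image $V$ of this measure under $t\mapsto-t$ has degree $2-N$ and satisfies $L^kV\geq0$ for all $k$. This holds on $Z$, hence on $\R^{1+N}$ by removability of the origin. The strong maximum principle, applied to a mollification of $V$, shows that $V\neq0$ on $\{t>0\}$. Lemma \ref{lem:comp} gives $\alpha(\DD)\geq N-2$, a contradiction.

\emph{Step 2.} Let $K=K_{A_1}$. If $g\in C^\infty(Z)$ has degree $-4$, the space-time convolution $K*g$ converges on $Z$, because $4<N+2$ and $|g|\leq Ct^{-2}$. It has degree $-2$, solves $L^1(K*g)=g$, and is therefore smooth on $Z$. Adding the positive function $K*(-\sum_kL^kw_k)$ to $w_1$, we achieve $\sum_kL^kw_k=0$. Approximating $K*\varrho^{-4}$ by a polynomial in $C^2(X)$, we obtain $h$.

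\emph{Step 3.} In order to approximate the $w_k$ without losing the conservation law, we introduce potentials. For $k\geq2$ let
$$\varphi_k(z)=\int\big[K(z-\zeta)-K(-\zeta)\mathbf 1_{\{\varrho(\zeta)>1\}}\big]w_k(\zeta)\,d\zeta.$$
The bracket is $O(\varrho(\zeta)^{-N-1})$ at infinity, so the integral converges, and $L^1\varphi_k=w_k$. A change of variables shows that $\varphi_k(\lambda\circ z)-\varphi_k(z)=\gamma_k\log\lambda$ for some constant $\gamma_k$. Thus $\varphi_k=\gamma_k\log\varrho+\varphi_k^0(\xi)$ with $\varphi^0_k\in C^\infty(X)$.

The function $w_1+\sum_{k\geq2}L^k\varphi_k$ has degree $-2$ and is annihilated by $L^1$ on $Z$, hence on $\R^{1+N}$. It is therefore smooth at the origin, so it vanishes. We have shown that
\begin{equation}\label{pot}
w_k=L^1\varphi_k\quad(k\geq2),\qquad w_1=-\sum_{k\geq2}L^k\varphi_k.
\end{equation}
Now replace each $\varphi_k^0$ by a polynomial which is close to it in $C^2(X)$. The functions defined by \eqref{pot} remain positive and take the form $\varrho^{-2}W_k(\xi)$. They still satisfy $\sum_kL^kw_k=0$, because the operators $L^k$ commute.
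\end{proof}

Let $\ell=(\ell_0,\ldots,\ell_{N+1})$ be the barycentric coordinates of a simplex in $\R^{1+N}$ which contains $X$ in its interior. Thus $\sum_j\ell_j=1$ and $\ell_j>0$ on $X$. The monomials $\ell^\gamma$ with $|\gamma|=m$ span $\PP_m$, so that
$$\CC_m=\Big\{\sum_{|\gamma|=m}a_\gamma\ell^\gamma:\ a_\gamma>0\mbox{ for all }\gamma\Big\}$$
is an open convex cone in $\PP_m$. Multiplication by $\sum_j\ell_j$ shows that $1\in\CC_m\subset\CC_{m+1}$.

\begin{lemma}\label{lem:polya}
{\rm(i)} A polynomial which is positive on $X$ belongs to $\CC_m$ for all large $m$.

{\rm(ii)} For all large $m$, every $\ell^\gamma$ with $|\gamma|=m$ belongs to $\CC_{2m}$.
\end{lemma}

\begin{proof}
(i) If $p>0$ on $X$, the polynomial $p+C(\varrho^4-1)^2$ is positive on the closed simplex for large $C$. Write it as a form in $\ell$. By P\'olya's theorem \cite[Theorem 56]{HLP}, its product with a sufficiently high power of $\sum_j\ell_j$ has only positive coefficients.

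(ii) By (i), there are $\eps>0$ and $d$ with $\ell_j-\eps\in\CC_d$ for all $j$. Let $m\geq d$ and write
$$\ell_{j_1}\cdots\ell_{j_m}=\eps^m+\sum_{s=1}^m\eps^{s-1}(\ell_{j_s}-\eps)\,\ell_{j_{s+1}}\cdots\ell_{j_m}.$$
On $X$, the sum is a nonnegative combination of monomials of degree at most $2m$, hence also of monomials of degree exactly $2m$. Since $\eps^m\in\CC_{2m}$, the claim follows.
\end{proof}

Fix $a_o>0$ with $W_1>a_o$ on $X$. Then fix $m\geq6$ so large that Lemma \ref{lem:polya}(ii) applies and
$$W_1-a_o,\,W_2,\ldots,W_M\in\CC_m,\qquad h\in\PP_m,\qquad q:=\LL^1h\in\CC_{2m}.$$
Let $\mathcal I$ consist of the pairs $(k,\gamma)$ with $1\le k\le M$ and $|\gamma|=m$, and of one further index $o$. We set
$$p_i=\ell^\gamma,\ \ D_i=A_k,\ \ g_i=\LL^kp_i\quad\mbox{for }i=(k,\gamma);\qquad p_o=1,\ \ D_o=A_1,\ \ g_o=\LL^11.$$
All $g_i$ lie in $\PP_{2m}$. Expanding the $W_k$ and $h$, we obtain numbers $a_i>0$ and $b_i\in\R$ with
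\begin{equation}\label{ab}
\sum_ia_ig_i=0,\qquad\sum_ib_ig_i=q.
\end{equation}
After multiplying $h$ by a small positive constant, we may assume $|b_i|<a_i$. From now on $i,j,k$ range over $\mathcal I$. The products $p_ip_k$ include all $\ell^\gamma$ with $|\gamma|=2m$. Since the cones $\CC_m$ and $\CC_{2m}$ are open, we can write
\begin{equation}\label{strict}
1=\sum_k\theta_kp_k,\qquad q=\sum_{i,k}q_{ik}\,p_ip_k,\qquad\mbox{ with all }\theta_k>0,\ q_{ik}>0.
\end{equation}

\begin{lemma}\label{lem:rigid}
There is $C>0$ such that all families $(\Lambda_i)_{i\in\mathcal I}$ of linear forms on $\PP_{2m}$ satisfy
$$\max_{i,j}\|\Lambda_i-\Lambda_j\|\leq C\max_{i,j,k}\,(\Lambda_i-\Lambda_j)(p_ip_k).$$
\end{lemma}

\begin{proof}
We may assume $\Lambda_o=0$. The right-hand side is nonnegative, continuous and positively homogeneous. It is thus enough to show that it vanishes only if all $\Lambda_i=0$. So suppose that $\Lambda_i(p_ip_k)\leq\Lambda_j(p_ip_k)$ for all $i,j,k$. The choice $j=o$ gives $\Lambda_i(p_ip_k)\leq0$, and the choice $i=o$, $k=j$ gives $\Lambda_j(p_j)\geq0$. As $\Lambda_i(p_i)=\sum_k\theta_k\Lambda_i(p_ip_k)$, all these numbers vanish. Consequently $\Lambda_j(p_ip_k)\geq0$ for all $i,j,k$. Thus $\Lambda_j$ is nonnegative on all $\ell^\gamma$ with $|\gamma|=2m$, and it vanishes at $p_j\in\CC_{2m}$. Hence $\Lambda_j=0$.
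\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:entire}]
We give each index $i$ a ladder of energy levels, and admit reactions which lower the total energy. Let $n$ be a large even integer. The set of species is $\mathcal S=\mathcal I\times\{0,\ldots,n\}$. The species $(i,e)$ has the tensor $D_i$ and the concentration
$$U_{i,e}=\varrho^{-2}a_{i,e}\,p_i(\xi),\qquad a_{i,0}=a_i+b_i,\quad a_{i,n}=a_i-b_i,\quad a_{i,e}=a_i/n\ \ (0<e<n).$$
Then $L_{D_i}U_{i,e}=\varrho^{-4}G_{i,e}(\xi)$ with $G_{i,e}=a_{i,e}g_i$. By \eqref{ab}, $G$ belongs to the finite-dimensional space
$$\VV=\Big\{F\in(\PP_{2m})^{\mathcal S}:\ \sum_{i,e}F_{i,e}=0\Big\}.$$
The network consists of all reactions
\begin{equation}\label{reac}
r:\quad(i,e_1)+(k,e_2)\ \rightleftharpoons\ (j,e_3)+(k,e_4)\qquad\mbox{ with }\ d_r:=e_1+e_2-e_3-e_4\geq1.
\end{equation}
Let $\omega_r\in\mathbb{Z}^{\mathcal S}$ be the stoichiometric vector of \eqref{reac}, and $F_r=p_ip_k\,\omega_r\in\VV$. We claim that, for large $n$,
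\begin{equation}\label{claim}
\Lambda\in\VV^*\setminus\{0\},\quad\Lambda(F_r)\geq0\mbox{ for all }r\quad\Longrightarrow\quad\Lambda(G)>0.
\end{equation}

Write $\Lambda(F)=\sum\Lambda_{i,e}(F_{i,e})$ with linear forms $\Lambda_{i,e}$ on $\PP_{2m}$. The hypothesis of \eqref{claim} says that these forms are not all equal, and that
\begin{equation}\label{dual}
(\Lambda_{j,e_3}+\Lambda_{k,e_4}-\Lambda_{i,e_1}-\Lambda_{k,e_2})(p_ip_k)\geq0\quad\mbox{ whenever }e_3+e_4<e_1+e_2.
\end{equation}
Put $\Delta_{i,e}=\Lambda_{i,e-1}-\Lambda_{i,e}$ for $1\leq e\leq n$. Taking $(j,e_3)=(i,e_1)$ and $e_4=e_2-1$ in \eqref{dual}, we see that $\Delta_{k,e}(p_ip_k)\geq0$ for all $i,k,e$. Let
$$\eps=\max_{i,k,e}\Delta_{i,e}(p_ip_k)=\Delta_{i_*,e_*}(p_{i_*}p_{k_*})\ge0.$$
The choice $e_3=e_1=e$, $e_4=e_2-1$ gives $(\Lambda_{i,e}-\Lambda_{j,e})(p_ip_k)\leq\eps$. By Lemma \ref{lem:rigid},
\begin{equation}\label{close}
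\|\Lambda_{i,e}-\Lambda_{o,e}\|\leq C\eps\quad\mbox{ for all }i,e,
\end{equation}
where, here and below, $C$ does not depend on $n$ or $\Lambda$. If $\eps=0$, then $\Lambda_{i,e}=\Lambda_{o,e}$ and $\Delta_{o,e}$ vanishes on all products $p_ip_k$, so that all the forms are equal. Hence $\eps>0$.

Next we let one molecule climb one level while its partner descends two. That is, we take $i=j=i_*$, $k=k_*$, $e_1=e_*-1$, $e_3=e_*$, $e_2=e$ and $e_4=e-2$ in \eqref{dual}. This gives
$$(\Delta_{k_*,e}+\Delta_{k_*,e-1})(p_{i_*}p_{k_*})\geq\eps\quad\mbox{ for }2\leq e\leq n.$$
Therefore $\Gamma_k:=\Lambda_{k,0}-\Lambda_{k,n}=\sum_e\Delta_{k,e}$ satisfies
$$\Gamma_k(p_ip_k)\geq0,\qquad\Gamma_{k_*}(p_{i_*}p_{k_*})\geq n\eps/2,\qquad\|\Gamma_k-\Gamma_o\|\leq C\eps.$$
Since $\sum_ea_{i,e}\leq3a_i$, it follows from \eqref{close}, \eqref{ab} and \eqref{strict} that
$$\Lambda(G)\geq\sum_e\Lambda_{o,e}\Big(\sum_ia_{i,e}g_i\Big)-C\eps=\Gamma_o(q)-C\eps\geq\Big(\frac n2\min_{i,k}q_{ik}-C'\Big)\eps.$$
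This proves \eqref{claim} for large $n$, which we now fix.

By \eqref{claim} and the separation theorem, $G$ is an interior point, relative to $\VV$, of the cone generated by the $F_r$. So the $F_r$ span $\VV$. Moreover $G-\eta\sum_rF_r$ lies in this cone for small $\eta>0$, so $G$ is a combination of all the $F_r$ with strictly positive coefficients.

It remains to switch on the backward reactions. For $\theta\geq0$ and $r$ as in \eqref{reac}, let
$$F_r^\theta=\big(a_{i,e_1}a_{k,e_2}\,p_ip_k-\theta^{d_r}a_{j,e_3}a_{k,e_4}\,p_jp_k\big)\,\omega_r\in\VV.$$
For $\theta=0$ this is a positive multiple of $F_r$. The linear map $(k_r)\mapsto\sum_rk_rF_r^0$ is thus onto $\VV$ and takes the value $G$ at a point with positive coordinates. Both properties persist under small perturbations of the map. Hence $G=\sum_rk_rF_r^\theta$ for some $\theta>0$ and $k_r>0$. Multiplied by $\varrho^{-4}$, this is the equation $L_{D_i}U_{i,e}=f_{i,e}(U)$ for the network \eqref{network} with $\kappa_r=\theta^{d_r}$. Detailed balance holds with $c^*_{i,e}=\theta^e$.
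\end{proof}

We now localize $U$. Number the species from $1$ to $P$, let $L=\operatorname{diag}(L_{D_i})$, and write $f(c)=B(c,c)$ with $B$ bilinear and symmetric.

\begin{lemma}\label{lem:inner}
There are $\mu\in(0,1/2)$ and $C,R>0$ with the following property. For every $T>0$ there is a linear map $y\mapsto z$ from $L^\infty((-T,0)\times\R^N)^P$ to $C([-T,0);C_0(\R^N)^P)$ such that $Lz=2B(U,z+y)$, $z(-T)\in C_c^\infty(B_{R\sqrt T})^P$ and
\begin{equation}\label{inner}
\|z(t)\|_\infty+|t|^{1/2}\|\nabla z(t)\|_\infty\leq C(T/|t|)^\mu\|y\|_\infty.
\end{equation}
\end{lemma}

\begin{proof}
Since $U$ has degree $-2$, the equation is invariant under parabolic dilations, and we may take $T=1$. Let $E$ be the solution operator of $Lz=2B(U,z)$ in $C_0(\R^N)^P$ from $t=-1$ to $t=-1/4$, and let $\MM\phi=(E\phi)(\cdot/2)$. For any solution of the inhomogeneous equation, the functions $z_n=z(-4^{-n},2^{-n}\,\cdot\,)$ satisfy
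$$z_{n+1}=\MM z_n+g_n,\qquad\|g_n\|_\infty\leq C\|y\|_\infty,$$
where $g_n\in C_0(\R^N)^P$ depends only on $y$, and linearly.

By Duhamel's formula, $E$ is the sum of the heat flow, which is a contraction, and an integral term. As $|U|\leq C(1+|x|^2)^{-1}$ for $t\in[-1,-1/4]$, this term maps the unit ball to a set of functions with uniformly bounded gradients and uniform decay at infinity. It is therefore compact. So the spectrum of $\MM$ outside the closed unit disc consists of isolated eigenvalues of finite multiplicity.

Choose $\mu\in(0,1/2)$ such that the circle $|\lambda|=4^\mu$ avoids the spectrum. Let $\Pi$ be the spectral projection associated with $|\lambda|>4^\mu$; it is real and of finite rank. By density, some finite-dimensional space $Y\subset C_c^\infty(\R^N)^P$ is mapped bijectively onto the range of $\Pi$ by $\Pi$. We define the initial value $z_0\in Y$ by
$$\Pi z_0=-\sum_{j\geq0}\MM^{-j-1}\Pi g_j,$$
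the inverses being taken on the range of $\Pi$. Then $\Pi z_n=-\sum_{j\geq n}\MM^{n-j-1}\Pi g_j$ is bounded by $C\|y\|_\infty$. Since $\|\MM^n(1-\Pi)\|\leq C4^{\mu n}$, we get $\|z_n\|_\infty\leq C4^{\mu n}\|y\|_\infty$, and the bound for $z(t)$ follows. The gradient bound follows from $z_0\in Y$ if $t\leq-1/4$, and from the smoothing of the heat flow on $[4t,t]$ otherwise.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th:blow}]
We may assume $x_0=0$, and we work on the time interval $[-T,0)$ with $T\leq1$. The torus is identified with the unit cube centered at $0$. Let $\chi\in C_c^\infty(\Omega;[0,1])$ be equal to $1$ near $0$. We look for
$$c=\chi(U+z)+y,$$
where $y\in L^\infty((-T,0)\times\Omega)^P$ is extended by zero and $z$ is given by Lemma \ref{lem:inner}. A direct computation shows that $Lc=B(c,c)$ in $\Omega$ if
$$Ly=\NN(y):=B(\chi z+y,\chi z+y)-\chi(1-\chi)B(U,U+2z)-[L,\chi](U+z),$$
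where $([L,\chi]v)_i=-2D_i\nabla\chi\cdot\nabla v_i-(D_i:\nabla^2\chi)v_i$.

The last two terms of $\NN(y)$ are supported away from $x=0$, where $U$ and $\nabla U$ are bounded. By \eqref{inner}, for $y,\tilde y$ in the ball of radius $2$ we therefore have
$$\|\NN(y)(t)\|_\infty\leq C\vartheta(t),\qquad\|\NN(y)(t)-\NN(\tilde y)(t)\|_\infty\leq C\vartheta(t)\|y-\tilde y\|_\infty,$$
with $\vartheta(t)=(T/|t|)^{2\mu}+|t|^{-1/2}(T/|t|)^\mu$. Since $\mu<1/2$, we have $\int_{-T}^0\vartheta\leq C\sqrt T$. The diffusion semigroup $S(t)$ on $\Omega$ with no-flux conditions is contractive in $L^\infty$ and preserves $\mathbf 1=(1,\ldots,1)$. For small $T$, the map
$$y\mapsto\mathbf 1+\int_{-T}^tS(t-t')\,\NN(y)(t')\,dt'$$
is thus a strict contraction of that ball. Its fixed point yields a weak solution $c$ of the system and of the boundary conditions, which is bounded on $[-T,t]$ for each $t<0$.

The initial value $\chi(U+z)(-T)+\mathbf 1$ is smooth, and constant near $\partial\Omega$. It is positive for small $T$, because $|z(-T)|\leq C$ while $U_i(-T)\geq(CT)^{-1}$ on the support of $z(-T)$. By quasi-positivity and uniqueness, $c\geq0$. Finally,
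$$c_i(t,0)=|t|^{-1}U_i(-1,0)+O(|t|^{-\mu})\quad\mbox{ as }t\nearrow0,$$
and $U_i(-1,0)>0$.
\end{proof}

\section{Proof of Theorem \ref{th:iff}}\label{S6}

Clearly (ii) implies (iii), and (iii) implies (i) by Theorem \ref{th:blow}. Assume (i). We use the truncated solutions of Section \ref{S4}, viewed as periodic functions on $\R^N$, and verify the hypothesis of Lemma \ref{lem:small}. For a block $J$ and $i\in J$, put $v_i=e^{-bt}(1+q_ic_i)$ and $w=\sum_{i\in J}v_i$. By {\bf(H4)} and \eqref{growth},
\begin{equation}\label{vi}
\sum_{i\in J}L_{D_i}v_i\leq0,\qquad L_{D_i}v_i\geq-Wv_i,\qquad W:=C(1+|c|).
\end{equation}

\emph{A monotone quantity.} The function $\Psi=t^{(\alpha-N+2)/2}\Phi$ has degree $2-N$, and $\mu_i:=L_{D_i}\Psi$ is continuous and nonnegative by (i). Since $\int\Psi(t,x)\,dx$ is a positive multiple of $t$, we have $\int\mu_i(t,x)\,dx>0$ for all $t>0$. For $0<t_0\leq T+1$, $x_0\in\R^N$ and $\tau>0$ with $t_0-\tau\in[0,T]$, let
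$$H(\tau)=\int_{\R^N}w(t_0-\tau,x_0+x)\,\Psi(\tau,x)\,dx.$$
The first inequality in \eqref{vi} and {\bf(H1)} give
\begin{equation}\label{mono}
H'(\tau)\geq\sum_{i\in J}\int_{\R^N}v_i(t_0-\tau,x_0+x)\,\mu_i(\tau,x)\,dx\geq0,\qquad H(\tau)\leq H(t_0)\leq Ct_0.
\end{equation}
With $t\in[0,T]$, $\rho\leq1$ and $t_0=t+\rho^2$, we obtain
\begin{equation}\label{crit}
\rho^{2-N}\int_{B_\rho(x_0)}w(t,x)\,dx\leq CH(\rho^2)\leq C.
\end{equation}
As the blocks cover all species, the left-hand side remains bounded if $w$ is replaced by $W$. We must show that $H(\rho^2)\to0$ uniformly.

\begin{lemma}\label{lem:drop}
For every $\eps>0$ there is $\delta>0$, independent of $n,t_0,x_0$, with the following property. If $0<r\leq1$, $[t_0-4r^2,t_0-r^2]\subset[0,T]$ and $H(2r^2)-H(r^2)\leq\delta$, then $H(r^2)\leq\eps$.
\end{lemma}

\begin{proof}
Suppose that this fails along a sequence $\delta\to0$; we omit the index of the sequence. Replace $v_i$ by $r^2v_i(t_0+r^2t,x_0+rx)$, and rescale $w$ and $W$ in the same way. Then \eqref{vi} holds on $[-4,-1]\times\R^N$, and by \eqref{crit}
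\begin{equation}\label{uloc}
\sup_{t,x}\int_{B_1(x)}(w+W)(t)\leq C.
\end{equation}
Moreover $H\geq\eps$ on $[1,4]$, while $H(2)-H(1)\to0$.

Fix $i\in J$. By \eqref{mono}, there are a fixed interval $I'\subset(-2,-1)$ and a fixed ball $B'$ such that $\eta:=\int_{I'\times B'}v_i\to0$. Following Moser \cite{Moser}, we pass to the logarithm. The function $g=\log(1+v_i/\eta)$ satisfies $L_{D_i}g\geq D_i\nabla g\cdot\nabla g-W$. Hence, for $\zeta\in C_c^\infty(\R^N)$,
\begin{equation}\label{log}
\frac d{dt}\int g\zeta^2\geq\frac1C\int|\nabla g|^2\zeta^2-C_\zeta.
\end{equation}
Since $0\leq g\leq|\log\eta|+v_i$, integration in time gives $\iint|\nabla g|^2\zeta^2\leq C_\zeta|\log\eta|$. Also $\int_{I'\times B'}g\leq1$. By Poincar\'e's inequality, $g/|\log\eta|\to0$ in $L^1(I'\times B_R)$ for every $R$. By \eqref{log}, the same holds at earlier times, that is, in $L^1(Q)$ with $Q=(-3,-2)\times B_R$. As $g\geq|\log\eta|/2$ where $v_i\geq\sqrt\eta$, we conclude that $v_i\to0$ in measure on $Q$. So $w\to0$ in measure on $Q$.

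The sequence $w$ is also uniformly integrable on $Q$. To see this, we use the duality argument of \cite[Section 7]{BFPR}. The matrix $A=\sum_{i\in J}v_iD_i/w$ is uniformly elliptic along the sequence, and each of its members is H\"older continuous on $[-3,-2]\times\R^N$. For $\Theta\in C_c^\infty(Q;[0,1])$, let $\varphi\geq0$ be the bounded solution of
$$-\partial_t\varphi-A:\nabla^2\varphi=\Theta\ \mbox{ on }(-3,-2)\times\R^N,\qquad\varphi(-2)=0.$$
By \eqref{vi}, $\int_Qw\Theta\leq\int w(-3)\varphi(-3)$. Comparison with a multiple of $\exp(-Ct-\sqrt{1+|x|^2})$ gives $\varphi\leq C_Re^{-|x|}$. The Aleksandrov--Krylov maximum principle \cite{Krylov} on a ball $B_{R'}$ then gives
$$\sup\varphi\leq C_{R'}\|\Theta\|_{L^{N+1}(Q)}+C_Re^{-R'}\quad\mbox{ for all }R'>R,$$
with constants depending on $A$ only through its ellipticity. In view of \eqref{uloc}, $\int_Qw\Theta\to0$ uniformly as $\|\Theta\|_{L^{N+1}(Q)}\to0$, which is the uniform integrability.

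Thus $w\to0$ in $L^1(Q)$ for every $R$. By \eqref{uloc} and the Gaussian decay of $\Psi$, we get $\int_2^3H\to0$. This contradicts $H\geq\eps$.
\end{proof}

Given $\eps>0$, take $\delta$ from Lemma \ref{lem:drop} and an integer $j_0$ such that $j_0\delta$ exceeds the uniform upper bound for $H$. Let $t_0=t+\rho^2$ and $r_j^2=2^j\rho^2$, with $\rho$ so small that $r_{j_0}\leq1$. If $t_0\geq4r_{j_0}^2$, then $H(2r_j^2)-H(r_j^2)\leq\delta$ for some $0\le j<j_0$, and so $H(\rho^2)\leq H(r_j^2)\leq\eps$. Otherwise $H(\rho^2)\leq C2^{j_0}\rho^2$ by \eqref{mono}. Together with \eqref{crit}, this proves $\kappa(\rho)\to0$, and (ii) follows from Lemma \ref{lem:small}. \qed

\section{Proof of Proposition \ref{prop:alpha}}\label{S7}

(i) The set $\DD$ lies in a segment of matrices $D(\lambda)=\lambda A+(1-\lambda)B$, $0\leq\lambda\leq1$, with $A,B\in\DD$. Write $K_\lambda=K_{D(\lambda)}$. The Fourier transform shows that $\partial_\lambda K_\lambda=t\,(A-B):\nabla^2K_\lambda$. Hence, for $\mu\in[0,1]$ and $t>0$,
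$$L_{D(\mu)}(tK_\lambda)=K_\lambda+(\lambda-\mu)\,t\,(A-B):\nabla^2K_\lambda=\partial_\lambda\big((\lambda-\mu)K_\lambda\big).$$
The function $V_1=t\int_0^1K_\lambda\,d\lambda$ is nonnegative, smooth on $Z$ and of degree $2-N$, and
$$L_{D(\mu)}V_1=(1-\mu)K_A+\mu K_B>0\quad\mbox{ for }t>0.$$
Lemma \ref{lem:barrier} gives $\alpha(\DD)>N-2$.

(ii) Suppose that $\alpha(\{A,B,\delta E\})\geq N-2$ along a sequence $\delta\to0$. Let $\Psi_\delta$ be the corresponding function $\Psi$ of Section \ref{S6}, extended by zero, and let $V_\delta(t,x)=\Psi_\delta(t/\sqrt\delta,x)$. This function has degree $2-N$ and satisfies, on $Z$,
$$\sqrt\delta\,\partial_tV_\delta\geq A:\nabla^2V_\delta,\qquad\sqrt\delta\,\partial_tV_\delta\geq B:\nabla^2V_\delta,\qquad\partial_tV_\delta\geq\sqrt\delta\,E:\nabla^2V_\delta.$$
We normalize $V_\delta$ so that the measure $\sigma$ in \eqref{polar} has mass one, and pass to a weak limit. By removability of the origin, we obtain a nonzero measure $V\geq0$ of degree $2-N$ with
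$$A:\nabla^2V\leq0,\qquad B:\nabla^2V\leq0,\qquad\partial_tV\geq0\quad\mbox{ on }\R^{1+N}.$$
Fix a nonzero $0\leq\zeta\in C_c^\infty((1,2))$ and define measures on $\R^N$ by $v_R=R^{-2}\int\zeta(t/R^2)\,V(dt,\cdot)$. Since $\partial_tV\geq0$, they are nondecreasing in $R$ and nonzero for large $R$. They are superharmonic for $A:\nabla^2$ and for $B:\nabla^2$, hence locally integrable functions. By homogeneity $v_R(x)=R^{2-N}v_1(x/R)$, so that $v_1\neq0$.

Let $G_A(x)=c_A\,(A^{-1}x\cdot x)^{(2-N)/2}$ be the fundamental solution of $-A:\nabla^2$. By the Riesz decomposition, $v_1=G_A*\pi_A+h_A$, where $h_A\geq0$ is a constant and $\pi_A\geq0$ is a measure with $\int(1+|y|)^{2-N}d\pi_A(y)<\infty$. Thus
$$v_R(x)=\int G_A(x-Ry)\,d\pi_A(y)+R^{2-N}h_A.$$
For $R\geq1$ we have $\int_{B_r}G_A(x-Ry)\,dx\leq C_r(1+|y|)^{2-N}$, and this integral tends to zero as $R\to\infty$ if $y\neq0$. Hence $v_R\to\pi_A(\{0\})\,G_A$ in $L^1_{loc}(\R^N)$. In the same way, $v_R\to\pi_B(\{0\})\,G_B$. The limit is at least $v_1$, so it is not zero. Therefore $G_A$ and $G_B$ are proportional, and so are $A$ and $B$, contrary to the assumption. \qed

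\begin{thebibliography}{99}

\bibitem{AT} S.~N. Armstrong and M.~Trokhimtchouk. Long-time asymptotics for fully nonlinear homogeneous parabolic equations. {\em Calc. Var. Partial Differential Equations}, 38:521--540, 2010.

\bibitem{Aronson} D.~G. Aronson. Non-negative solutions of linear parabolic equations. {\em Ann. Scuola Norm. Sup. Pisa}, 22:607--694, 1968.

\bibitem{Bear} J.~Bear. {\em Dynamics of Fluids in Porous Media}. Elsevier, New York, 1972.

\bibitem{BFPR} D.~Bothe, A.~Fischer, M.~Pierre, and G.~Rolland. Global wellposedness for a class of reaction-advection-anisotropic-diffusion systems. {\em J. Evol. Equ.}, 17:101--130, 2017. arXiv:1602.02798.

\bibitem{BDD} H.~Bouton, L.~Desvillettes, and H.~Dietert. Simple proofs for the existence of smooth solutions to a reaction-diffusion system modeling reversible chemistry. arXiv:2605.23709, 2026.

\bibitem{CGV} M.~C. Caputo, T.~Goudon, and A.~F. Vasseur. Solutions of the 4-species quadratic reaction-diffusion system are bounded and $C^\infty$-smooth, in any space dimension. {\em Anal. PDE}, 12:1773--1804, 2019.

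\bibitem{CRS} C.~Collot, P.~Rapha\"el, and J.~Szeftel. On the stability of type I blow up for the energy super critical heat equation. {\em Mem. Amer. Math. Soc.}, 260, 2019.

\bibitem{CDM} C.~Cort\'azar, M.~del Pino, and M.~Musso. Green's function and infinite-time bubbling in the critical nonlinear heat equation. {\em J. Eur. Math. Soc.}, 22:283--344, 2020.

\bibitem{Daners} D.~Daners. Heat kernel estimates for operators with boundary conditions. {\em Math. Nachr.}, 217:13--41, 2000.

\bibitem{FMT} K.~Fellner, J.~Morgan, and B.~Q. Tang. Global classical solutions to quadratic systems with mass control in arbitrary dimensions. {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 37:281--307, 2020.

\bibitem{Fischer} J.~Fischer. Global existence of renormalized solutions to entropy-dissipating reaction-diffusion systems. {\em Arch. Ration. Mech. Anal.}, 218:553--587, 2015.

\bibitem{FMTY} W.~E. Fitzgibbon, J.~Morgan, B.~Q. Tang, and H.-M. Yin. Reaction-diffusion-advection systems with discontinuous diffusion and mass control. {\em SIAM J. Math. Anal.}, 53:6771--6803, 2021.

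\bibitem{GV} T.~Goudon and A.~Vasseur. Regularity analysis for systems of reaction-diffusion equations. {\em Ann. Sci. \'Ec. Norm. Sup\'er.}, 43:117--142, 2010.

\bibitem{HLP} G.~H. Hardy, J.~E. Littlewood, and G.~P\'olya. {\em Inequalities}. Cambridge University Press, second edition, 1952.

\bibitem{Kanel} Ya.~I. Kanel. Solvability in the large of a system of reaction-diffusion equations with the balance condition. {\em Differential Equations}, 26:331--339, 1990.

\bibitem{Krylov} N.~V. Krylov. Sequences of convex functions and estimates of the maximum of the solution of a parabolic equation. {\em Siberian Math. J.}, 17:226--236, 1976.

\bibitem{Moser} J.~Moser. A Harnack inequality for parabolic differential equations. {\em Comm. Pure Appl. Math.}, 17:101--134, 1964.

\bibitem{Pierre} M.~Pierre. Global existence in reaction-diffusion systems with control of mass: a survey. {\em Milan J. Math.}, 78:417--455, 2010.

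\bibitem{PS1} M.~Pierre and D.~Schmitt. Blowup in reaction-diffusion systems with dissipation of mass. {\em SIAM Rev.}, 42:93--106, 2000.

\bibitem{PS2} M.~Pierre and D.~Schmitt. Examples of finite time blow up in mass dissipative reaction-diffusion systems with superquadratic growth. {\em Discrete Contin. Dyn. Syst.}, 43:1686--1701, 2023.

\bibitem{Souplet} Ph.~Souplet. Global existence for reaction-diffusion systems with dissipation of mass and quadratic growth. {\em J. Evol. Equ.}, 18:1713--1720, 2018.

\bibitem{Wang} L.~Wang. On the regularity theory of fully nonlinear parabolic equations: II. {\em Comm. Pure Appl. Math.}, 45:141--178, 1992.

\end{thebibliography}
\end{document}
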